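# T-embeddings and the band-centre conductivity of graphene with random hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-energy Kubo conductivity $\sigma$ of the honeycomb lattice with independent positive hopping amplitudes, as a function of the two anisotropy parameters. The dc limit is taken after averaging over an arbitrarily small window of these parameters. At every disorder strength $\beta$, the tensor $\sigma$ is finite and positive definite on a set of parameters of positive measure, and $\det\sigma$ obeys an exact sum rule. The clean value $4e^2/\pi h$ is almost everywhere a *strict* upper bound for the geometric mean of the principal conductivities, so the "minimal conductivity" of graphene is not universal under chiral disorder. The squared resistivity typically exceeds its clean value by an amount of exact order $\beta^2$, uniformly over $0<\beta<\infty$. The proofs combine the known Harnack property of periodic media, rederived from the maximum principle behind t-embeddings, with a volume estimate in the action variables of the dimer model. As a by-product, the zero-temperature surface tension of the disordered dimer model has positive curvature at almost every slope.

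## 1. Introduction

### 1.1. General context

Disorder is expected to turn a generic two-dimensional conductor into an insulator. For the Anderson model, pure point spectrum at every disorder is the subject of the recent preprint [OAI]. Random hopping on a bipartite lattice is the classical conjectured exception. Gade and Wegner [GW, Ga] predicted that the conductivity of such *chiral* systems at zero energy stays finite, positive and dependent on the disorder; see also [GLL]. Motrunich, Damle and Huse [MDH] described this phase for the honeycomb lattice with positive amplitudes, which models graphene with bond disorder, and related it to dimers with random weights.

Two questions arise for this model.

* Is the conductivity finite and nonzero at *every* disorder strength? For general chiral systems, a transition to an insulator at strong disorder is predicted in [KOPM].
* Does it keep the clean value $4e^2/\pi h$? Continuum computations give this value for a random vector potential [LFSG] and, up to small corrections, for more general chiral disorder [OGM1, OGM2].

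The rigorous results on chiral disorder closest to these questions concern chains and strips [GS, Sh]. We know of no published proof of a finite positive conductivity in a planar model of this kind. For generic anisotropy, in the sense explained below, we answer the first question affirmatively and the second negatively.

To rederive a known property of periodic media, we use an idea of Chelkak, Laslier and Russkikh [CLR], which builds on [KS, KLRR]. The product of a zero mode on the black sublattice and a zero mode on the white one is a closed form. Primitives of such forms are t-embeddings, origami maps and harmonic functions on T-graphs. The last of these obey a maximum principle, however degenerate the embedding is. We apply this to larger and larger periodic pieces of the random medium.

For a fixed periodic medium, the outcome is a Monge–Ampère equation already known from [KOS, MR, PR]. What is new here is its passage to the conductivity of the disordered system, and the proof that it becomes a *strict* inequality in the limit.

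### 1.2. Basic concepts and assumptions

The honeycomb lattice has black sites $b_x$ and white sites $w_x$, $x\in\mathbb Z^2$. Edges of types $0,1,2$ join $b_x$ to $w_x$, $w_{x+e_1}$, $w_{x+e_2}$ respectively.

**Assumption 1.1.** The amplitude of the edge of type $j$ at $b_x$ is
$$t_j(x)=\exp(\beta\xi_j(x)+B_j),\qquad B_0=0,\quad B=(B_1,B_2)\in\mathbb R^2,\quad\beta>0 .$$
The $\xi_j(x)$ are i.i.d., have mean zero, take values in $[-1,1]$, and have a density bounded by $\rho$.

The parameter $B$ is the anisotropy, or uniform strain. The Hamiltonian is
$$H=\begin{pmatrix}0&K\\K^*&0\end{pmatrix},\qquad (Kf)(x)=t_0(x)f(x)+t_1(x)f(x+e_1)+t_2(x)f(x+e_2).$$
Let $X_j$ be multiplication by $x_j$ on both sublattices, and put $v_j=i[H,X_j]$. Let $\tau$ be the expected trace per unit cell. The Kubo–Greenwood conductivity at zero energy with broadening $\eta>0$ (cf. [AG]), in units of $e^2/h$ per spin, is
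$$\sigma^\eta_{jk}(B)=2\eta^2\,\tau\big(v_j(H^2+\eta^2)^{-1}v_k(H^2+\eta^2)^{-1}\big).$$
Fix a continuous compactly supported probability density $\chi$ on $\mathbb R^2$. We define the *dc conductivity* by
$$\sigma(B)=\lim_{\varepsilon\downarrow0}\ \lim_{\eta\downarrow0}\int\chi(y)\,\sigma^\eta(B+\varepsilon y)\,dy .\tag{1.1}$$
The determinant of $\sigma$ is the same in lattice and in Cartesian coordinates. The value $4e^2/\pi h$ for two spins corresponds to $\det\sigma=4/\pi^2$.

Let $H^{(L)}$ be obtained by repeating the amplitudes of $\{0,\dots,L-1\}^2$ periodically, and set
$$q_L(B)=\mathbb P\big(0\in\operatorname{spec}H^{(L)}\big).$$
This is the probability that some twist of the boundary conditions of an $L\times L$ sample produces a zero mode. It measures the sensitivity to boundary conditions in the spirit of [ET].

### 1.3. Conductivity at the band centre

**Theorem 1.2.** *For every $\beta>0$ the following hold.*

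(i) *The measures $\sigma^\eta(B)\,dB$ converge vaguely as $\eta\downarrow0$. For almost every $B$, the limit (1.1) exists, is finite and does not depend on $\chi$.*

(ii) *One has $\det\sigma\le4/\pi^2$ almost everywhere, and*
$$\int_{\mathbb R^2}\det\sigma(B)\,dB=2 .$$
*In particular, the metallic set $\mathcal M=\{B:\sigma(B)\text{ is positive definite}\}$ has area at least $\pi^2/2$.*

(iii) *The functions $q_L$ converge weak-$\ast$ in $L^\infty$ to $\frac{\pi^2}4\det\sigma$. In particular, $\limsup_Lq_L(B)>0$ for almost every fixed $B\in\mathcal M$.*

By (ii), $\mu(dB)=\frac12\det\sigma(B)\,dB$ is a probability measure equivalent to Lebesgue measure on $\mathcal M$. On this set, let $\lambda_\pm$ be the eigenvalues of $\sigma$, and define $\alpha\ge0$ by
$$\sqrt{\det\sigma(B)}=\frac2{\sqrt{\pi^2+\alpha(B)}} .$$
Thus $\alpha/4$ is the excess of the squared resistivity over its clean value. Our main result determines its order of magnitude.

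**Theorem 1.3.** *For every $\beta>0$,*
$$\int\log\alpha\,d\mu\ \ge\ \log\frac{\beta^2}{e\rho^2}.\tag{1.2}$$
*In particular, $\det\sigma(B)<4/\pi^2$ for almost every $B\in\mathbb R^2$. Moreover, there is a constant $C(\rho)$ such that, for all $\beta>0$,*
$$\int\Big|\log\frac\alpha{\beta^2}\Big|\,d\mu\le C(\rho),\qquad\int\big|\log\big((1+\beta)\lambda_\pm\big)\big|\,d\mu\le C(\rho).\tag{1.3}$$

By Markov's inequality, outside a set of arbitrarily small $\mu$-measure we have $\alpha\asymp\beta^2$ and $\lambda_\pm\asymp(1+\beta)^{-1}$, with constants independent of $\beta$. So weak disorder lowers $\sqrt{\det\sigma}$ by order $\beta^2$. Strong disorder produces metals of arbitrarily small conductivity.

Disorder also *enlarges* the metallic set, whose area is $\pi^2/2$ in the clean model. Indeed, by (1.2) and Jensen's inequality,
$$|\mathcal M|=\tfrac12\int(\pi^2+\alpha)\,d\mu\ \ge\ \tfrac12\Big(\pi^2+\frac{\beta^2}{e\rho^2}\Big).$$

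These are statements about almost every $B$. We do not prove that $\sigma^\eta(B)$ converges without the averaging in (1.1), and we make no claim at a prescribed point such as $B=0$. See Section 4.4.

### 1.4. Ground states of the disordered dimer model

Let $\mathbb G_L$ be the honeycomb graph on the $L\times L$ torus. Write $\xi_e$ and $B_e$ for the variables attached to an edge $e$. Put
$$\mathcal E(B)=\lim_{L\to\infty}L^{-2}\max_M\sum_{e\in M}(\xi_e+B_e),$$
where $M$ runs over the perfect matchings of $\mathbb G_L$. The Legendre transform $\mathcal E^\vee$ is the zero-temperature surface tension. It is defined on the triangle of slopes $\Delta=\{s_1,s_2\ge0,\ s_1+s_2\le1\}$.

**Theorem 1.4.** *The limit $\mathcal E$ exists almost surely and is deterministic. The Hessian of $\mathcal E^\vee$ is positive definite at almost every slope, and $\int_\Delta|\log\det\nabla^2\mathcal E^\vee|\,ds\le C(\rho)$.*

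The analogous curvature statement for a single optimal path with general weights is a long-standing problem [ADH], which we do not address.

In Section 2 we identify the conductivity with the Hessian of the dimer free energy. Section 3 contains the t-embedding argument and the proof of Theorem 1.2. Theorems 1.3 and 1.4 are proved in Section 4.

## 2. The setup: conductivity and dimers

In this section we express $\sigma$ through a single convex function, and we show that periodic media approximate this function.

### 2.1. Preliminaries

For a convex function $u$ on a planar domain, let $D^2u$ be its Hessian measure and $u^\vee$ its Legendre transform. Its Monge–Ampère measure is $\mathrm{MA}(u)(S)=|\partial u(S)|$. We use three standard facts; see [Fi] and [Mc, Section 4].

* **(C1)** If $u_n\to u$ locally uniformly, then $D^2u_n\to D^2u$ and $\mathrm{MA}(u_n)\to\mathrm{MA}(u)$ vaguely.
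* **(C2)** The pointwise Hessian $\nabla^2u$ exists almost everywhere. The absolutely continuous parts of $D^2u$ and $\mathrm{MA}(u)$ have densities $\nabla^2u$ and $\det\nabla^2u$.
* **(C3)** If $u$ is finite on $\mathbb R^2$, then $\mathrm{MA}(u)$ is the image under $\nabla u^\vee$ of Lebesgue measure on $\{u^\vee<\infty\}$. If $\mathrm{MA}(u)$ is absolutely continuous, then $\nabla^2u(\nabla u^\vee(s))$ is the inverse of $\nabla^2u^\vee(s)$ for almost every such $s$.

### 2.2. The Kubo formula as a Hessian

Define
$$R^\eta(B)=\tfrac12\tau\log(K^*K+\eta^2),\qquad R(B)=\lim_{\eta\downarrow0}R^\eta(B).$$
The limit is monotone. Proposition 2.3 will show that it is finite.

**Lemma 2.1.** *The function $R^\eta$ is convex, and $\sigma^\eta=2\nabla^2R^\eta$.*

*Proof.* Fix $a\in\mathbb R^2$ and replace $B$ by $B+\zeta a$ with $\zeta\in\mathbb C$. Then $K$ is holomorphic in $\zeta$, with derivative $K'=[K,a\cdot X]$. Put $A=K^*K+\eta^2$ and $\widetilde A=KK^*+\eta^2$. Since $\tau$ is a trace on covariant operators, $\partial_\zeta\tau\log A=\tau(A^{-1}K^*K')$. Hence
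$$\partial_{\bar\zeta}\partial_\zeta\,\tau\log A=\tau\big(A^{-1}K'^*(1-KA^{-1}K^*)K'\big)=\eta^2\tau\big(A^{-1}K'^*\widetilde A^{-1}K'\big)\ge0 .$$
Changing $\operatorname{Im}\zeta$ conjugates $K$ by a diagonal unitary, so $\tau\log A$ depends only on $\operatorname{Re}\zeta$. Therefore
$$\partial_a^2R^\eta=2\eta^2\tau(A^{-1}K'^*\widetilde A^{-1}K').$$
On the other hand, $H^2+\eta^2=\widetilde A\oplus A$, and the off-diagonal blocks of $a\cdot v$ are $iK'$ and $-iK'^*$. This gives $a\cdot\sigma^\eta a=4\eta^2\tau(A^{-1}K'^*\widetilde A^{-1}K')$. ∎

### 2.3. Periodic approximations

Take the weighted black-to-white adjacency matrix of $\mathbb G_L$ at $B=0$. For $j=1,2$, multiply by $z_j$ the edges of type $j$ that leave the fundamental domain. Call the result $K_L(z)$, and set
$$P_L(z)=\det K_L(z),\qquad N_L(x)=\int_{[0,2\pi]^2}\log|P_L(e^{x+i\theta})|\,\frac{d\theta}{4\pi^2},\qquad R_L(B)=\frac{N_L(LB)}{L^2}.$$
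The Ronkin function $N_L$ is convex. After conjugation by $e^{B\cdot X}$, the Bloch matrices of the periodic operator with anisotropy $B$ are $K_L(e^{LB+i\theta})$.

Let $Z_L$ be the total weight of the perfect matchings of $\mathbb G_L$, with edge weights $t_j(x)$. A matching contributing to the monomial $z^p$ of $P_L$ has $Lp_j$ edges of type $j$. By Kasteleyn's theorem, its sign depends only on $p$ (see [KOS]). Mahler's inequality bounds the modulus of this monomial on the torus $|z_j|=e^{x_j}$ by $\binom L{p_1}\binom L{p_2}e^{N_L(x)}$. Consequently
$$R_L\le L^{-2}\log Z_L\le R_L+L^{-1}\log4 .\tag{2.1}$$
There are at most $3^{L^2}$ perfect matchings, and three of them use a single type of edge. So, with an absolute constant $C$,
$$|R_L(B)-\max(0,B_1,B_2)|\le\beta+C .\tag{2.2}$$

The convergence of $R_L$ to $R$ is not automatic, because we have no control of the small singular values of $K_L$. Positivity of the weights replaces such control. For a set $Q$ of sites, let $Z_L(Q)$ be the total weight of the perfect matchings of $\mathbb G_L\setminus Q$. The next lemma uses path switching, as in [KRS].

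**Lemma 2.2.** *If $Q$ contains $k$ sites of each colour, then*
$$\mathbb E\log Z_L(Q)\le\mathbb E\log Z_L+k\log(2e^\beta L^6).$$

*Proof.* Put $n=L^2$. Call an $n$-tuple $(M_1,\dots,M_n)$ of partial matchings *balanced* if, for each $x$, the sites $b_x$ and $w_x$ are left uncovered by equally many $M_i$. Let $W_m$ be the total weight of the balanced tuples that leave $m$ black sites uncovered, counted with multiplicity. Then
$$W_0=Z_L^n,\qquad\prod_{y\in(\mathbb Z/L)^2}Z_L(Q+y)\le W_{kn}.$$

Given a balanced tuple with $m\ge1$, choose $x,i,j$ such that $M_i$ misses $b_x$ and $M_j$ misses $w_x$. If $M_j$ covers $b_x$, then $b_x$ is an end of a path in $M_i\triangle M_j$, and we exchange the two matchings along this path. The path enters each of its white sites through an edge of $M_j$, so it avoids $w_x$.

In either case $M_j$ now misses both $b_x$ and $w_x$, and we add the edge $b_xw_x$ to it. The new tuple is balanced, and the weight has been multiplied by $t_0(x)\ge e^{-\beta}$. The old tuple can be recovered from the new one, the triple $(x,i,j)$, and whether an exchange took place.

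Hence $W_m\le2n^3e^\beta W_{m-1}$. Iterate this, take logarithms and expectations, and use translation invariance of the law. ∎

Let $R_{\rm cl}$ denote $R$ at $\beta=0$. It is the Ronkin function of $1+z_1+z_2$.

**Proposition 2.3.** *Almost surely, $R_L\to R$ locally uniformly. Moreover, $0\le R-R_{\rm cl}\le\min(\beta,\beta^2)$.*

*Proof.* Fix $B$, and let $K^{(L)}$ be the periodic operator. Then $R_L$ is at most the trace per cell of $\frac12\log(K^{(L)*}K^{(L)}+\eta^2)$. Approximating the logarithm uniformly by polynomials shows that the expectation of this trace tends to $R^\eta$. So $\limsup\mathbb ER_L\le R$, and $R$ is finite by (2.2).

For the converse, let $\Lambda=\{w_x:x\in\{1,\dots,L-1\}^2\}$. Compress $K^*K+\eta^2$ to $\Lambda$, use operator concavity of the logarithm, and let $\eta\downarrow0$. This gives
$$2(L-1)^2R\le\mathbb E\log\det(K^*K)_\Lambda .$$
All black neighbours of $\Lambda$ lie in the fundamental domain. By the Cauchy–Binet formula, and since a determinant is bounded by the permanent,
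$$\det(K^*K)_\Lambda=\sum_S|\det K_{S,\Lambda}|^2\le\sum_QZ_L(Q)^2 .$$
Here $Q=\mathbb G_L\setminus(S\cup\Lambda)$ has $2L-1$ sites of each colour, so there are at most $L^{4L}$ terms. We discard those that vanish identically.

Changing one of the $3L^2$ variables $\xi_e$ changes $\log Z_L(Q)$ by at most $2\beta$. By McDiarmid's inequality, $\log Z_L(Q)$ is sub-Gaussian about its mean, with variance parameter $3\beta^2L^2$. Together with Lemma 2.2 this yields
$$\mathbb E\max_Q\log Z_L(Q)\le\mathbb E\log Z_L+O\big(L^{3/2}\sqrt{\log L}\big).$$
By (2.1), we conclude that $R\le\liminf\mathbb ER_L$.

The same concentration bound for $\log Z_L$ gives almost sure convergence at all rational $B$. Convexity makes the convergence locally uniform.

Finally, let $Z_L^{\rm cl}$ be $Z_L$ at $\beta=0$. Jensen's inequality, applied in both directions, gives
$$\log Z^{\rm cl}_L\le\mathbb E\log Z_L\le\log Z_L^{\rm cl}+L^2\log\mathbb Ee^{\beta\xi}.$$
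It remains to note that $\log\mathbb Ee^{\beta\xi}\le\min(\beta,\beta^2)$. ∎

By (2.2), both $R_L^\vee$ and $R^\vee$ are finite exactly on $\Delta$, where they are bounded in modulus by $\beta+C$. Almost surely, $R_L^\vee\to R^\vee$ locally uniformly in the interior of $\Delta$.

## 3. T-embeddings and Dirac points

We now show that a periodic medium has, for almost every $B$, either no zero modes or exactly two Dirac points, whatever its period. This is the Harnack property of [KOS]. Here it is derived from the maximum principle on T-graphs.

### 3.1. Closed forms and the maximum principle

Let $f^\circ$ and $f^\bullet$ be functions on the white and black sites of the infinite lattice, with $Kf^\circ=0$ and $K^{\mathsf T}f^\bullet=0$. To the dual edge that crosses $bw$ with $b$ on its right, assign the value $f^\bullet(b)\,t_{bw}\,f^\circ(w)$. The two equations say that this form is closed. It therefore has a primitive $\Phi$, defined on the hexagons; cf. [CLR, Section 3.2].

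**Lemma 3.1.** *Let $f^\circ,f^\bullet$ be real. If $\Phi$ has a weak local maximum at a hexagon $v$, then $f^\circ$ or $f^\bullet$ vanishes at a corner of $v$.*

*Proof.* When one leaves $v$ through its six sides in cyclic order, the black site is alternately on the right and on the left. Each corner belongs to two sides. If neither function vanishes at a corner, the product of the six increments of $\Phi$ is therefore $(-1)^3$ times a positive number. But a product of six nonpositive numbers is nonnegative. ∎

**Lemma 3.2.** *Let $F^\circ,F^\bullet$ be complex solutions that vanish nowhere. For $u\in\mathbb R$, put $f_u^\circ=\operatorname{Re}(e^{iu}F^\circ)$ and $f^\bullet_u=\operatorname{Re}(e^{-iu}F^\bullet)$. Let $\Phi_u$ be primitives of the corresponding forms, smooth in $u$. If $(u,v)\mapsto\Phi_u(v)$ attains its supremum, then $F^\circ$ has constant argument modulo $\pi$.*

*Proof.* Fix a value of $u$ at which the supremum is attained. Call a hexagon *maximal* if $\Phi_u$ equals the supremum there. Call a site *null* if $f_u^\circ$ or $f_u^\bullet$ vanishes there. By Lemma 3.1, some corner of a maximal hexagon is null. Suppose it is a white site $w$.

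The form vanishes on the three edges at $w$, so all three hexagons around $w$ are maximal. Thus $\partial_u\Phi_u$ vanishes on each of them. For every neighbour $b$ of $w$, it follows that
$$0=\partial_u\big(f_u^\bullet(b)f^\circ_u(w)\big)=-f_u^\bullet(b)\operatorname{Im}\big(e^{iu}F^\circ(w)\big).$$
The last factor is nonzero, because $w$ is null and $F^\circ(w)\neq0$. So every neighbour of $w$ is again a null corner of a maximal hexagon.

The same argument applies to black sites. By connectedness all sites are null, so $e^{iu}F^\circ$ is purely imaginary. ∎

### 3.2. Periodic t-embeddings

Call a zero $z\in(\mathbb C^*)^2$ of $P_L$ *regular* if no cofactor of $K_L(z)$ vanishes. For $L=1$ all zeros are regular.

**Lemma 3.3.** *Almost surely, $P_L$ has finitely many irregular zeros.*

*Proof.* Let $L\ge2$, and regard the $3L^2$ edge weights as complex variables. The adjacency matrix of a connected regular bipartite graph is fully indecomposable. By a theorem of Frobenius [BR, Chapter 9], its determinant is an irreducible polynomial, and its cofactors are nonzero polynomials of smaller degree. So the set $V\subset(\mathbb C^*)^{3L^2}$ on which the determinant and some cofactor both vanish has codimension at least two.

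The set of pairs (weights, irregular zero) is isomorphic to $V\times(\mathbb C^*)^2$, and so has dimension at most $3L^2$. Hence its fibres over the weights are finite outside a proper algebraic subset. This subset has probability zero. ∎

At a regular zero $z=e^{LB+i\theta}$, the adjugate of $K_L(z)$ has rank one and no zero entries. Its columns and rows give nowhere vanishing solutions $F^\circ_z$ and $F^\bullet_z$ for the periodic weights with anisotropy $B$. Under translation by $Le_j$, they are multiplied by $e^{i\theta_j}$ and $e^{-i\theta_j}$ respectively.

**Proposition 3.4.** *Let $z\notin\mathbb R^2$ be a regular zero of $P_L$.*

(i) *The only regular zeros on the torus $\{|z'_1|=|z_1|,\ |z'_2|=|z_2|\}$ are $z$ and $\bar z$.*

(ii) *The numbers $z_1\partial_1P_L(z)$ and $z_2\partial_2P_L(z)$ are linearly independent over $\mathbb R$.*

*Proof.* Let $z'=e^{LB+i\theta'}$ be a regular zero on this torus. Consider the closed forms
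$$d\mathcal T=F^\bullet_{z'}\,t\,F_z^\circ,\qquad d\mathcal O=\overline{F^\bullet_{z'}}\,t\,F^\circ_z .$$
Their multipliers are $e^{i(\theta-\theta')}$ and $e^{i(\theta+\theta')}$. For $z'=z$, their primitives are the t-embedding and the origami map. For any $|\gamma|=1$, the function
$$\Phi_u=\tfrac12\operatorname{Re}\big(\gamma(\mathcal T+e^{2iu}\mathcal O)\big)$$
is a coordinate of the T-graph $\mathcal T+e^{2iu}\mathcal O$. It is a primitive as in Lemma 3.2, for the pair $\gamma F_z^\circ$, $F^\bullet_{z'}$. Since $z$ is not real, the argument of $F_z^\circ$ is not constant modulo $\pi$. So $\Phi$ cannot attain its supremum.

A closed form with multipliers $(m_1,m_2)\ne(1,1)$ has a primitive with the same multipliers. Indeed, any primitive satisfies $\Psi(v+Le_j)=m_j\Psi(v)+c_j$ with $(1-m_2)c_1=(1-m_1)c_2$. Adding a suitable constant removes both $c_j$.

(i) If $z'\ne z,\bar z$, we may thus choose $|\mathcal T|$ and $|\mathcal O|$ periodic. Take a hexagon that maximizes $|\mathcal T|+|\mathcal O|$, and choose $\gamma$ and $u$ so that $2\Phi_u$ equals this maximum there. Then $\Phi$ attains its supremum, a contradiction.

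(ii) Take $z'=z$. We may again choose $|\mathcal O|$ periodic, while $\mathcal T$ has additive periods $\pi_1,\pi_2$. If these were linearly dependent over $\mathbb R$, then $\operatorname{Re}(\gamma\mathcal T)$ would be periodic for some $\gamma$. Maximizing $\operatorname{Re}(\gamma\mathcal T)+|\mathcal O|$ would give the same contradiction.

By Jacobi's formula, $z_j\partial_jP_L(z)$ is a nonzero constant $c$, independent of $j$, times the sum of $d\mathcal T$ over the edges carrying $z_j$. These edges are crossed by a dual cycle of the torus. Hence $z_1\partial_1P_L=\pm c\pi_2$ and $z_2\partial_2P_L=\pm c\pi_1$. ∎

The *amoeba* of $P_L$ is the set of $x\in\mathbb R^2$ such that $P_L$ has a zero on the torus $|z_j|=e^{x_j}$. Let $\mathcal D_L$ be the amoeba scaled by $L^{-1}$. By Floquet theory, $\mathcal D_L=\{B:0\in\operatorname{spec}H^{(L)}\}$. For an interior lattice point $p$ of $L\Delta$, let $A_p$ be the area of the hole of the amoeba on which $\nabla N_L=p$. If there is no such hole, put $A_p=0$.

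**Corollary 3.5.** *Almost surely, $\mathrm{MA}(R_L)=\pi^{-2}\mathbf 1_{\mathcal D_L}\,dB$. In the interior of $\Delta$,*
$$\mathrm{MA}(R_L^\vee)=\pi^2\,ds+\nu_L,\qquad\nu_L=L^{-2}\sum_pA_p\,\delta_{p/L}.\tag{3.1}$$

*Proof.* By Lemma 3.3 and Proposition 3.4(i), each torus contains finitely many zeros. Jensen's formula then shows that $N_L$ is differentiable. It also shows that $\partial_1N_L(x)$ is the average over $\phi$ of the winding number $n(\phi)$ of $P_L(\cdot,e^{x_2+i\phi})$ along the circle $|z_1|=e^{x_1}$. Since $P_L$ is real, $n$ is an even function.

Discard the finitely many $x$ whose torus contains an irregular zero. Let $U$ consist of the remaining $x$ whose torus contains a non-real zero.

For $x\in U$, the zeros on the torus are $e^{x\pm i\theta(x)}$, and they are nondegenerate by Proposition 3.4(ii). So $U$ is open and $\theta$ is locally smooth. The function $n$ jumps by $+1$ at one zero and by $-1$ at the other. The same holds with the variables exchanged, so locally
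$$\nabla N_L=\mathrm{const}+\pi^{-1}(\pm\theta_2,\pm\theta_1).$$
The form $d\log z_1\wedge d\log z_2$ vanishes on a complex curve. Its real part gives $dx_1\wedge dx_2=d\theta_1\wedge d\theta_2$. By convexity, $\det\nabla^2N_L=\pi^{-2}$ on $U$, and $\nabla N_L$ is injective there.

For the remaining $x\notin U$, all zeros on the torus are real. Then $n$ is constant off $\{0,\pi\}$, and likewise for the other variable, so $\nabla N_L(x)\in\mathbb Z^2$. Finally, the amoeba differs from $U$ by a null set. Both formulas follow after rescaling. ∎

The case $L=1$ gives $\mathrm{MA}(R_{\rm cl}^\vee)=\pi^2\,ds$.

### 3.3. Proof of Theorem 1.2

The convex functions $R^\eta$ converge to $R$ locally uniformly. By Lemma 2.1 and (C1), $\sigma^\eta\,dB\to2D^2R$ vaguely. Lebesgue's differentiation theorem for measures and (C2) now give (i), with
$$\sigma=2\nabla^2R\quad\text{almost everywhere}.\tag{3.2}$$

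By Proposition 2.3, Corollary 3.5 and (C1), almost surely $\pi^{-2}\mathbf 1_{\mathcal D_L}\,dB\to\mathrm{MA}(R)$ vaguely. Hence $\mathrm{MA}(R)$ has a density bounded by $\pi^{-2}$. By (C2) and (3.2), this density is $\frac14\det\sigma$. By (C3), its integral is $|\Delta|=\frac12$. This proves (ii).

Taking expectations in the same convergence proves the first claim of (iii). The second follows from Fatou's lemma, applied to $1-q_L$ on bounded measurable sets. ∎

## 4. Areas of holes and the non-universality of the conductivity

By (3.1) and (C1), the measures $\nu_L$ converge vaguely in the interior of $\Delta$, almost surely, to the deterministic nonnegative measure
$$\nu=\mathrm{MA}(R^\vee)-\pi^2\,ds .$$
Let $a=\det\nabla^2R^\vee-\pi^2$ be the density of its absolutely continuous part, and write $\langle f\rangle=2\int_\Delta f\,ds$. By (C3) and (3.2), the measure $\mu$ is the image of the uniform law on $\Delta$ under $\nabla R^\vee$. For almost every $s$,
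$$\sigma(\nabla R^\vee(s))=2\big(\nabla^2R^\vee(s)\big)^{-1},\qquad\alpha(\nabla R^\vee(s))=a(s).\tag{4.1}$$

We therefore have to show that the holes do not close up as $L\to\infty$. The reason is that their areas are action variables, so weights with many small holes occupy too little volume. In one dimension, sum rules have been derived from a related large deviation argument in [GNR].

### 4.1. Action variables

Let $L\ge3$ and $g=\frac12(L-1)(L-2)$. The logarithms of positive weights on $\mathbb G_L$, modulo gauge transformations, form the space $\mathcal X=H^1(\mathbb G_L,\mathbb R)$ of dimension $L^2+1$. Its coordinates are the logarithmic monodromies along a $\mathbb Z$-basis of cycles, and they normalize its Lebesgue measure. We need the following results.

* **(S1)** [KO, Theorems 1–3]. The curve $P_L=0$ is a Harnack curve of degree $L$, smooth for generic weights. Its $g$ compact real ovals project to the boundaries of the holes. Its intersections with the three coordinate lines are given by the monodromies of the $3L$ zigzag cycles. The cofactors associated with a fixed site vanish simultaneously at $g$ points $\zeta_1,\dots,\zeta_g$, one on each oval. The zigzag monodromies, the curve and these points determine the weights up to gauge.
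* **(S2)** [KO]. A Harnack curve with given intersections with the coordinate lines is determined by the areas of its holes.
* **(S3)** [GK], [GI, Theorem 1.1]. The graph $\mathbb G_L$ is a spine of a surface of genus $g$ whose boundary components are the zigzag cycles. The intersection form of this surface defines a Poisson bracket on $\mathcal X$. Its symplectic leaves are obtained by fixing the zigzag monodromies. On a generic leaf, the pairs $(\log|z_1(\zeta_i)|,\log|z_2(\zeta_i)|)$ are Darboux coordinates.

**Proposition 4.1.** *For every Borel set $S\subset[0,\infty)^g$,*
$$\mathbb P\big((A_p)_p\in S\big)\le(\rho/\beta)^{L^2+1}(4\beta L)^{3L-1}\,|S| .$$

*Proof.* Condition on the weights of a spanning tree of $\mathbb G_L$. The fundamental cycles of the other $L^2+1$ edges $e$ form a $\mathbb Z$-basis, and their logarithmic monodromies are $\pm\beta\xi_e+\mathrm{const}$. So the law of the weights has density at most $(\rho/\beta)^{L^2+1}$ on $\mathcal X$.

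By (S3), another $\mathbb Z$-basis consists of $3L-1$ zigzag cycles and a symplectic family of $2g$ cycles. Thus Lebesgue measure on $\mathcal X$ is the product of Lebesgue measure in the zigzag coordinates and the Liouville measure of the leaves. Each zigzag coordinate lies in $[-2\beta L,2\beta L]$. It remains to prove that, on a generic leaf, the set $\{(A_p)\in S\}$ has Liouville measure at most $|S|$.

Discard the null set of singular curves, and normalize the constant term of $P_L$ to be $1$. On a leaf, only the coefficients $h_p$ of the interior monomials $z^p$ vary. By (S1), the leaf injects into the set of tuples $(h,\zeta_1,\dots,\zeta_g)$. The forms
$$\Omega_p=\frac{z^p\,d\log z_1}{z_2\,\partial_2P_L}$$
are a basis of holomorphic differentials on the curve, and they are real on the ovals.

Put $x_j=\log|z_j|$. Differentiating $P_L=0$ at a real point gives
$$z_1\partial_1P_L\,dx_1+z_2\partial_2P_L\,dx_2+\sum_pz^p\,dh_p=0 .$$
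This has two consequences. First, the Liouville form is
$$\bigwedge_i(dx_1\wedge dx_2)(\zeta_i)=\pm\det[\Omega_p(\zeta_i)]\wedge dh .$$
Second, the area enclosed by the projection of the $i$-th oval has $h_p$-derivative $\pm\oint_i\Omega_p$, with a sign that depends only on $i$.

The determinant $\det[\Omega_p(\zeta_i)]$ never vanishes on the product of the ovals; this argument is taken from [KO]. Otherwise, a nonzero real holomorphic differential would vanish on each oval. Its number of zeros on an oval is even, so it would have at least $2g>2g-2$ zeros, which is impossible.

The determinant thus has constant sign on the product of the ovals. By multilinearity, the integral of its modulus over this product is
$$\Big|\det\Big[\oint_i\Omega_p\Big]\Big|=\Big|\det\frac{\partial A}{\partial h}\Big| .$$
By (S2), the map $h\mapsto A$ is injective. Integrating over $\{h:A(h)\in S\}$ therefore gives at most $|S|$. ∎

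### 4.2. Two estimates for the limit measure

Put $\ell(s)=s_1s_2(1-s_1-s_2)$ and $\Delta_\delta=\{s\in\Delta:\ell(s)\ge\delta\}$. Below, $C$ denotes absolute constants.

Let $u$ be any of $R_L^\vee$, $R^\vee$, $R_{\rm cl}^\vee$. It is convex and bounded in modulus by $\beta+C$, so its subgradients at distance $\delta$ from $\partial\Delta$ are at most $C(1+\beta)/\delta$. Together with the divergence theorem, this gives
$$\mathrm{MA}(u)(\Delta_\delta)\le C(1+\beta)^2\delta^{-2},\qquad|D^2u|(\Delta_\delta)\le C(1+\beta)\delta^{-1}.\tag{4.2}$$

**Lemma 4.2.** *Let $\varphi=\psi\ell^4$, where $\psi$ is continuous and strictly positive on $\Delta$. Then*
$$2\int\varphi\,d\nu\ \ge\ \kappa\exp\langle\log\varphi\rangle,\qquad\kappa=\frac{\beta^2}{e\rho^2}.\tag{4.3}$$

*Proof.* By (4.2), the contribution of $\{\ell<\delta\}$ to $\int\varphi\,d\nu_L$ is $O(\delta^2)$, uniformly in $L$. So $\int\varphi\,d\nu_L\to\int\varphi\,d\nu$ almost surely.

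Fix $T>\int\varphi\,d\nu$. With probability tending to one, $(A_p)$ lies in the simplex
$$S=\Big\{A_p\ge0,\ \sum_p\varphi(p/L)A_p\le TL^2\Big\},\qquad|S|=\frac{(TL^2)^g}{g!\,\prod_p\varphi(p/L)} .$$
We have $g\sim L^2/2$. The Riemann sums $g^{-1}\sum_p\log\varphi(p/L)$ converge to $\langle\log\varphi\rangle$, since the singularities of $\log\ell$ are logarithmic. By Proposition 4.1 and Stirling's formula,
$$\mathbb P\big((A_p)\in S\big)\le\exp\Big(g\Big[\log\frac{2eT\rho^2}{\beta^2}-\langle\log\varphi\rangle+o(1)\Big]\Big).$$
The left side tends to one, so $2T\ge\kappa\exp\langle\log\varphi\rangle$. ∎

The next lemma is the classical variational formula from Szegő's theorem.

**Lemma 4.3.** *Let $\nu$ be any nonnegative measure in the interior of $\Delta$ with $\int\ell^4\,d\nu<\infty$, and let $a$ be the density of its absolutely continuous part. If the inequality in (4.3) holds with some $\kappa>0$ for all such $\psi$, then $\langle\log a\rangle\ge\log\kappa$.*

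*Proof.* By Lusin's theorem for the finite measure $ds+\ell^4\nu$, the inequality extends to Borel functions $\psi$ bounded away from $0$ and $\infty$. Take $\psi=\varepsilon'$ on a null set carrying the singular part of $\nu$, and
$$\psi=\max\big(\varepsilon',\,1/\max(a\ell^4,\varepsilon)\big)$$
elsewhere. Letting $\varepsilon'\downarrow0$ gives
$$1\ge\kappa\exp\big(\langle\log\ell^4\rangle-\langle\log\max(a\ell^4,\varepsilon)\rangle\big).$$
Now let $\varepsilon\downarrow0$ and use monotone convergence. ∎

The matching upper bound comes from comparison with the clean model.

**Lemma 4.4.** *For all $\beta>0$, one has $\nu(\Delta_\delta)\le C\beta^2\delta^{-3}$. Consequently $\int\ell^4\,d\nu\le C\beta^2$.*

*Proof.* For convex $u,v$ and a smooth compactly supported $\omega$,
$$\int\omega\,d\big(\mathrm{MA}(u)-\mathrm{MA}(v)\big)=\tfrac12\int(u-v)\operatorname{cof}(\nabla^2\omega):dD^2(u+v).$$
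For smooth $u,v$, this follows by integrating by parts twice, because the cofactor matrix of a Hessian is divergence free. The general case follows by mollification and (C1).

Take $u=R^\vee$ and $v=R^\vee_{\rm cl}$, so that the left side is $\int\omega\,d\nu$. Choose $\omega\ge0$ equal to $1$ on $\Delta_\delta$, supported in $\Delta_{\delta/2}$, and with $|\nabla^2\omega|\le C\delta^{-2}$. Proposition 2.3 gives $|u-v|\le\min(\beta,\beta^2)$. By (4.2), the right side is at most
$$C\delta^{-3}(1+\beta)\min(\beta,\beta^2)\le2C\beta^2\delta^{-3}.$$
The second claim follows by summing over dyadic $\delta$. ∎

### 4.3. Proofs of Theorems 1.3 and 1.4

*Proof of Theorem 1.3.* Lemmas 4.2–4.4 give
$$\langle\log(a/\beta^2)\rangle\ge-\log(e\rho^2).\tag{4.4}$$
By (4.1), this is (1.2). For every nonnegative function $f$ on $\Delta$,
$$\langle\log^+f\rangle\le\langle f\ell^4\rangle+\langle\log\ell^{-4}\rangle .\tag{4.5}$$
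Lemma 4.4 therefore gives $\langle\log^+(a/\beta^2)\rangle\le C$. Since $|\log f|=2\log^+f-\log f$, the first bound in (1.3) follows from (4.4). In particular, $\alpha>0$ almost everywhere on $\mathcal M$. Off $\mathcal M$ we have $\det\sigma=0$ almost everywhere, so $\det\sigma<4/\pi^2$ almost everywhere in the plane.

Let $k_\pm$ be the eigenvalues of $(1+\beta)^{-1}\nabla^2R^\vee$. By (4.2) and (4.5), $\langle\log^+k_\pm\rangle\le C$. Furthermore,
$$\langle\log k_++\log k_-\rangle=\Big\langle\log\frac{\pi^2+a}{(1+\beta)^2}\Big\rangle\ge-C(\rho).$$
This is clear for $\beta\le1$, and it follows from (4.4) for $\beta\ge1$. Hence $\langle|\log k_\pm|\rangle\le C(\rho)$. By (4.1), this is the second bound in (1.3). ∎

*Proof of Theorem 1.4.* We indicate the dependence on $\beta$ by a subscript. Since there are at most $3^{L^2}$ perfect matchings, $(\beta L^2)^{-1}\log Z_L$ at anisotropy $\beta B$ differs by at most $\beta^{-1}\log3$ from the normalized maximum that defines $\mathcal E(B)$. By Proposition 2.3, applied to all integer $\beta$, the limit $\mathcal E$ exists, is deterministic, and satisfies
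$$|\beta^{-1}R_\beta(\beta B)-\mathcal E(B)|\le\beta^{-1}\log3 .$$
So $\beta^{-1}R_\beta^\vee\to\mathcal E^\vee$ uniformly on $\Delta$ as $\beta\to\infty$. By (C1), $\beta^{-2}\nu_\beta\to\mathrm{MA}(\mathcal E^\vee)$ vaguely in the interior of $\Delta$.

The bound of Lemma 4.4 is uniform in $\beta$, so the integrals of $\psi\ell^4$ converge as well. Thus $\mathrm{MA}(\mathcal E^\vee)$ satisfies (4.3) with $\kappa=1/(e\rho^2)$, and it gives $\ell^4$ an integral at most $C$. Lemma 4.3 and (4.5) complete the proof as above. ∎

### 4.4. Discussion

*Location of the metallic set.* The gradient bound preceding (4.2) shows that most of the mass of $\mu$ lies in a disc of radius $C(1+\beta)$. By (1.3), $\mathcal M$ occupies a fraction of this disc that is bounded below uniformly in $\beta$.

At weak disorder one can say more. Let $\mathcal D_{\rm cl}$ be the clean semimetallic region, where $1,e^{B_1},e^{B_2}$ satisfy the triangle inequalities. As $\beta\to0$, Proposition 2.3 and (C1) give $\det\sigma\to4\pi^{-2}\mathbf 1_{\mathcal D_{\rm cl}}$ weak-$\ast$. Since $\det\sigma\le4\pi^{-2}$, it follows that $|\mathcal D_{\rm cl}\setminus\mathcal M|\to0$. In particular, $\mathcal M$ then fills most of any small fixed neighbourhood of the isotropic point.

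*Positivity of the amplitudes.* It is used in (2.1), in Lemma 3.1 and in (S1). Our results say nothing about random signs or phases, so they do not conflict with the transition predicted in [KOPM] for general chiral systems.

*What remains open.* We have not shown that $B=0$ belongs to $\mathcal M$, or that the averaging in (1.1) can be removed. We have also not excluded a singular part of the limit of $\sigma^\eta\,dB$, carried by a null set of anisotropies. The singularity of the density of states predicted in [Ga, MDH] is not addressed here.
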